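\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\esp}{\vspace{.2cm}}
\newcommand{\reff}[1]{(\ref{#1})}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\ca}{{\mathcal A}}
\newcommand{\cd}{{\mathcal D}}
\newcommand{\cf}{{\mathcal F}}
\newcommand{\cg}{{\mathcal G}}
\newcommand{\cp}{{\mathcal P}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\bt}{{\mathbf t}}
\newcommand{\bs}{{\mathbf s}}
\newcommand{\ind}{{\bf 1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\Ent}{\operatorname{Ent}}

\title[Conditioned lattice trees and polyominoes]{Local limits of conditioned lattice trees and polyominoes: the half-plane case}
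\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a uniform lattice tree of $\Z^2$ with $n$ vertices, seen from its lowest vertex, converges locally to a random infinite tree with a unique spine. We obtain the same result for polyominoes. The limit is characterized by a grafting formula similar to the one satisfied by Kesten's tree, and we give a necessary and sufficient condition for convergence to it. Conditioning on the number of leaves leads to the same limit. The main step of the proof is a power-law lower bound on the critical generating function, obtained by an entropy argument.
\end{abstract}

\keywords{Lattice tree, polyomino, branched polymer, local limit, Kesten's tree}
\subjclass[2020]{60K35, 82B41, 60J80, 05B50}

\maketitle

\section{Introduction}

A critical Galton-Watson (GW) tree conditioned to be large converges locally to the tree with one infinite spine studied by {\sc Kesten} \cite{k86}, see the survey of {\sc Janson} \cite{j}. {\sc Abraham} and {\sc Delmas} \cite{ad} explained why so many conditionings give this limit. Grafting a large tree on a fixed finite tree multiplies its probability by an explicit factor, and these factors determine Kesten's tree. Convergence is then reduced to a ratio limit theorem.

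\esp The argument of \cite{ad} uses the independence of disjoint sub-trees, and we consider here a classical model in which this independence is lost. Embed a critical Poisson GW tree in $\Z^2$ with independent nearest-neighbor steps. Condition the tree to have $n$ vertices and the embedding to be one-to-one. The image is then uniformly distributed on the \emph{lattice trees} with $n$ vertices containing the origin, see {\sc Borgs}, {\sc Chayes}, {\sc van der Hofstad} and {\sc Slade} \cite{bchs}. Lattice trees are the standard model of branched polymers. They are expected to belong to the same universality class as \emph{polyominoes}, the finite connected subsets of $\Z^2$. In both models, the number $a_n$ of objects of size $n$ up to translation is believed to be of order $n^{-\theta}\lambda^n$ with $\theta=1$, see {\sc Parisi} and {\sc Sourlas} \cite{ps}.

\esp {\sc Madras} \cite{m99} proved the ratio limit theorem $a_{n+1}/a_n\to\lambda$, see also {\sc Madras} and {\sc Peters} \cite{mp}. To our knowledge, no local limit has been constructed for either of these planar models. The closest results concern other situations. In high dimension, the lace expansion gives mean-field asymptotics, see {\sc Hara} and {\sc Slade} \cite{hs}, and {\sc van der Hofstad} \cite[Section 5.3]{vdh} raised in that setting the problem of constructing the infinite lattice tree. Continuum branched polymers in dimensions two and three can be counted exactly, see {\sc Brydges} and {\sc Imbrie} \cite{bi} and {\sc Kenyon} and {\sc Winkler} \cite{kw}. The local limit of planar \emph{directed} animals, which are exactly solvable too, was found by {\sc H\'enard}, {\sc Maurel-Segala} and {\sc Singh} \cite{hms}. Finally, {\sc Lawler}, {\sc Schramm} and {\sc Werner} \cite{lsw} constructed the infinite self-avoiding walk in a half-plane. They rely on the relation of {\sc Kesten} \cite{k63} for irreducible bridges. Its counterpart for animals would be the divergence of $\sum_n a_n\lambda^{-n}$, which is not known.

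\esp We call \emph{animal} an object of either family, and we root it, as is usual in enumeration, at the leftmost vertex of its lowest row. We give it the critical weight $w(\bt)=\lambda^{-|\bt|}$. We define an operation $\bt\circledast_j\bs$, which slides $\bs$ horizontally against $\bt$ at height $j$ and joins them through two new vertices. Our main result, Theorem \ref{theo:main}, states that there is a unique law of an infinite animal $\tau^*$ in the upper half-plane such that
\[
\P(\tau^*\in\bt\circledast_jE)=\lambda^{-|\bt|-2}\,\P(\tau^*\in E)
\]
for all $\bt$, $j$ and $E$. This animal is connected and has one end. For random animals $\tau_n$ whose sizes go to infinity, the two following properties are equivalent:
\begin{itemize}
\item $\tau_n$ satisfies the grafting formula asymptotically;
\item for every $h$, the first $h$ rows of $\tau_n$ converge in total variation to those of $\tau^*$.
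\end{itemize}
We deduce in Theorem \ref{theo:ex} the convergence to $\tau^*$ of:
\begin{itemize}
\item[(i)] the uniform lattice tree, or the uniform polyomino, with $n$ vertices;
\item[(ii)] the critically weighted animal conditioned to have $n$ leaves.
\end{itemize}
No unproved hypothesis is involved. We do not treat the limit seen from a uniformly chosen vertex, nor higher dimensions.

\esp For a GW tree, the grafting formula gives the law of the limit at once. Here uniqueness is the whole difficulty, since a solution could give no mass to the animals that can be taken apart by sliding. Sliding was used by {\sc Madras} \cite{m95} to prove $\theta\geq 1/2$. What matters for us is that the number of admissible heights $j$ does not depend on $\bs$. We show that uniqueness follows as soon as the sum of $\mathrm{diam}(\bt)\,w(\bt)$ over the animals of diameter at most $R$ exceeds $R^\varepsilon$ for infinitely many $R$. This bound is Theorem \ref{theo:power}. If typical diameters are of order $n^\nu$, it reads
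\[
\theta<1+\nu .
\]
Cutting an animal in two pieces, in the spirit of {\sc Bovier}, {\sc Fr\"ohlich} and {\sc Glaus} \cite{bfg}, only gives the non-strict inequality. To gain a power, we regrow one of the two pieces at many scales and measure how much the other piece reveals about these modifications. One step of this argument is a telescoping sum of entropies, an idea which goes back to {\sc Derriennic} \cite{d} and to {\sc Kaimanovich} and {\sc Vershik} \cite{kv}.

\esp Section \ref{sec:back} introduces the topology, the grafting operation and a ratio estimate. Section \ref{sec:main} contains the main result, and Section \ref{sec:ex} applies it to the conditionings (i) and (ii). The estimate needed for uniqueness is derived in Section \ref{sec:cuts} from the power-law bound, which is proved in Section \ref{sec:power}.

\section{Technical background on animals}
\label{sec:back}

\subsection{First notations}

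Let $(e_1,e_2)$ be the canonical basis of $\Z^2$. Row $i$ is $\Z\times\{i\}$ and column $i$ is $\{i\}\times\Z$. A lattice tree is a finite connected subgraph of $\Z^2$ without cycles. A polyomino is a finite connected induced subgraph of $\Z^2$. One of these two families is fixed throughout, and its elements are called animals.

Let $\T$ be the set of animals whose root is the origin. For an animal $\bt$, we write $|\bt|$ for its number of vertices, $H(\bt)$ and $W(\bt)$ for the numbers of rows and of columns it meets, and $D(\bt)=\max(H(\bt),W(\bt))$. Let $a_n$ be the number of $\bt\in\T$ with $|\bt|=n$. By concatenation, $a_na_m\leq a_{n+m}$, and $\lambda=\lim a_n^{1/n}=\sup a_n^{1/n}$ is finite, see \cite{kla,kle}. We set $z=1/\lambda$ and $w(\bt)=z^{|\bt|}$. Thus
\begin{equation}\label{eq:mass}
\sum_{|\bt|=n}w(\bt)=\mathrm{e}^{-o(n)}\quad\text{and}\quad\sum_{|\bt|\leq n}w(\bt)\leq n.
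\end{equation}
Sums over animals are taken up to translation unless otherwise stated.

\subsection{The set of animals}

For $\bt\in\T$ and $h\geq0$, the restriction $r_h(\bt)$ consists of:
\begin{itemize}
\item the subgraph of $\bt$ induced by rows $0,\ldots,h$;
\item the partition of the vertices of $\bt$ in row $h$, two vertices being equivalent if a path of $\bt$ joins them without going below row $h$.
\end{itemize}
The map $r_h$ takes countably many values, and $r_{h+1}$ determines $r_h$. Let $\cf_h$ be the $\sigma$-field generated by $r_h$. The algebra $\cf=\bigcup_h\cf_h$ contains the singletons. We call a set $E\in\cf$ \emph{plain} if, for some $h$, it depends only on the subgraph induced by rows $0,\ldots,h$.

Let $\bar\T$ be the set of consistent sequences $(\omega_h,h\geq0)$ with $\omega_h\in r_h(\T)$. It contains $\T$, and we also view the elements of $\cf$ as subsets of $\bar\T$. Each element of $\bar\T\setminus\T$ defines an infinite subgraph of the half-plane with finite rows. For $\bar\T$-valued random variables, we write
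\[
\dist(\tau_n)\underset{n\to+\infty}{\longrightarrow}\dist(\tau)
\]
if the law of $r_h(\tau_n)$ converges in total variation to the law of $r_h(\tau)$ for every $h$. This implies local convergence around the root.

\subsection{Grafting}

For two finite subsets $\ba,\bb$ of $\Z^2$, we set
\[
\gap(\ba,\bb)=\min\{y_1-x_1;\ x\in\ba,\ y\in\bb,\ |x_2-y_2|\leq1\},
\]
with $\min\emptyset=+\infty$. An edge $e$ of an animal $\bt$ is a \emph{cut} if the vertices of $\bt$ can be split in two sets $\ba$ and $\bb$ such that $e$ is the only edge of $\Z^2$ between them and $\gap(\ba,\bb)\geq0$. Both sides are then animals. A cut of $\bt$ is also a cut of every sub-animal of $\bt$ which contains it. We denote by $\ell(\bt)$ the largest number of cuts of $\bt$ on a self-avoiding path of $\bt$.

Let $\bt,\bs\in\T$ and $2\leq j<H(\bt)$. Translate $\bs$ so that its lowest row is row $j$ and $\gap(\bt,\bs)=2$. Call a pair $(x,y)$ tight if it achieves this minimum.
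\begin{itemize}
\item If some tight pair lies in a single row, take the lowest such pair, move $\bs$ (and $y$) one step to the right, and set $p=x+e_1$, $q=x+2e_1$.
\item Otherwise, take the first tight pair in lexicographic order, and set $p=x+e_1$, $q=y-e_1$. These two points are vertical neighbors.
\end{itemize}
We define $\bt\circledast_j\bs\in\T$ as the union of $\bt$, of the translate of $\bs$ and of the path $x,p,q,y$. For polyominoes, all induced edges are added. For $E\subset\T$, we set
\[
\bt\circledast_jE=\{\bt\circledast_j\bs;\ \bs\in E\}
\quad\text{and}\quad
E_{\bt,j}=\{\bs\in\T;\ \bt\circledast_j\bs\in E\}.
\]

\begin{lem}\label{lem:graft}
Let $\bt\in\T$ and $2\leq j<H(\bt)$.
\begin{itemize}
\item[(i)] The map $\bs\mapsto\bt\circledast_j\bs$ is one-to-one and adds $|\bt|+2$ vertices. The edge $pq$ is a cut of $\bt\circledast_j\bs$, with sides $\bt\cup\{p\}$ and $\bs\cup\{q\}$.
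\item[(ii)] If $E\in\cf$, then $\bt\circledast_jE$ and $E_{\bt,j}$ belong to $\cf$.
\item[(iii)] If $j\geq h+2$, then $\bt\circledast_j\bs$ and $\bt$ agree in rows $0,\ldots,h$, and $E_{\bt,j}$ is plain for every $E\in\cf_h$.
\end{itemize}
\end{lem}

\begin{proof}
In the row of $x$ and the two adjacent rows, $\bs$ has no vertex to the left of the column of $y$. In the row of $y$ and the two adjacent rows, $\bt$ has no vertex to the right of the column of $x$. In the second case of the construction, there is moreover no tight pair in a single row. It follows that $p$ and $q$ are new vertices, that no edge of $\Z^2$ joins $\bt$ to $\bs\cup\{q\}$ or $p$ to $\bs$, and that $\gap(\bt\cup\{p\},\bs\cup\{q\})\geq0$. In particular $p$ is the only vertex outside $\bt$ adjacent to $\bt$, and $q$ is the only neighbor of $p$ outside $\bt$. So $\bs$ can be recovered, which gives (i).

The translation and the points $p,q$ depend only on the rows of $\bs$ which end up at height at most $H(\bt)$. For $h\geq H(\bt)+2$, the restrictions $r_h(\bt\circledast_j\bs)$ and $r_{h-j}(\bs)$ therefore determine each other. Suppose that $r_h(\bt')=r_h(\bt\circledast_j\bs)$, and remove $\bt$, $p$ and $q$ from $\bt'$. The remaining graph is connected. Indeed, each of its vertices above row $h$ is connected to row $h$, and the excursions above row $h$ of a path of $\bs$ can be replaced by paths of $\bt'$, since the partitions agree. This graph is thus a translate of some $\bs'\in\T$ with $r_{h-j}(\bs')=r_{h-j}(\bs)$, and $\bt'=\bt\circledast_j\bs'$. This gives (ii).

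If $j\geq h+2$, all the new vertices lie above row $h$, and $pq$ is a bridge. Hence $r_h(\bt\circledast_j\bs)=r_h(\bt\cup\{p\})$, where $p$ depends only on the first rows of $\bs$. This gives (iii).
\end{proof}

The proof of (ii) also shows that $\bs\mapsto\bt\circledast_j\bs$ extends to a bimeasurable bijection from $\bar\T$ onto the subset of $\bar\T$ associated with $\bt\circledast_j\T\in\cf$.

\subsection{A ratio estimate}

We use the pattern theorem of Madras \cite[Theorem 2.1 and Proposition 3.1]{m99}, which covers both families. Let $P_1\neq\emptyset$ and $P_2$ be disjoint finite sets of sites, such that arbitrarily large animals contain $P_1$ and avoid $P_2$. The theorem states that, for some $c>0$ and all large $n$, the animals of size $n$ in which this pattern has fewer than $cn$ translated occurrences have total weight at most $\mathrm{e}^{-cn}$.

Fix $h\geq 0$. A site $v$ above row $h$ is a \emph{slot} of $\bt\in\T$ if the vertices of $\bt$ other than $v$ in the $5\times5$ square centered at $v$ are exactly $v-e_2$, $v-e_2\pm e_1$ and $v-2e_2$. Let $N_0(\bt)$ and $N_1(\bt)$ be the numbers of empty and of occupied slots. No slot lies in the square of another one: the vertex below the higher of the two would lie in the square of the other one and have two horizontal neighbors in $\bt$, which forces the slots to coincide. Consequently, filling or emptying a slot does not change the set of slots. Filling a slot adds one vertex and one leaf (a vertex of degree one), and does not change $r_h(\bt)$. Notice also that $\bt$ has at least as many leaves as slots.

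The next lemma is a variant of the ratio arguments of \cite{k63,m99}, in which the first rows are prescribed.

\begin{lem}\label{lem:ratio}
Let $A(\bt)$ be either the size or the number of leaves of $\bt$. Set $u_n(E)=\sum_{\bt\in E,\,A(\bt)=n}w(\bt)$ and $u_n=u_n(\T)$. Then $u_n$ is finite. If $u_n\geq\mathrm{e}^{-o(n)}$, then $u_{n+1}(E)-u_n(E)=o(u_n)$ for every $E\in\cf$.
\end{lem}

\begin{proof}
Let $E\in\cf_h$. Consider the pattern made of an empty slot whose vertical stem has $h+2$ vertices. Each of its occurrences gives a slot above row $h$. So the animals of size $k$ with fewer than $ck$ slots have weight at most $\mathrm{e}^{-ck}$ for $k$ large. This shows that $u_n$ is finite.

Group together the animals which differ only by the occupation of their slots. In a group with $S$ slots, under the normalized weight $w$, the variable $N_1$ is binomial with parameters $S$ and $z/(1+z)$. The groups which contain an animal of size $k$ have total weight at most $2k$ by \reff{eq:mass}. Let $\eta>0$. By Hoeffding's inequality, the animals of size $k$ such that $N_0=0$ or $|N_1/(N_0+1)-z|>\eta$ have a weight which is exponentially small in $k$. Filling one slot gives the identity
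\[
z\sum_{\bt\in E,\,A(\bt)=n}w(\bt)\ind_{\{N_0(\bt)\geq1\}}=\sum_{\bt\in E,\,A(\bt)=n+1}w(\bt)\frac{N_1(\bt)}{N_0(\bt)+1}\cdot
\]
As $|\bt|\geq A(\bt)$ and $N_1(\bt)\leq|\bt|$, we get $z|u_{n+1}(E)-u_n(E)|\leq\eta u_{n+1}+\mathrm{e}^{-c'n}$ for some $c'>0$ and $n$ large. The case $E=\T$ gives $u_{n+1}/u_n\to1$, and the general case follows.
\end{proof}

\section{Main result}
\label{sec:main}

\begin{theo}\label{theo:main}
There exists a random variable $\tau^*$ with values in $\bar\T\setminus\T$, unique in distribution, such that for all $\bt\in\T$, $2\leq j<H(\bt)$ and $E\in\cf$:
\begin{equation}\label{eq:graft}
\P(\tau^*\in\bt\circledast_jE)=z^{|\bt|+2}\,\P(\tau^*\in E).
\end{equation}
Almost surely, $\tau^*$ is connected and has one end, and each finite set of its vertices is separated from infinity by a single edge. In particular, in the case of lattice trees, $\tau^*$ is a tree with a unique infinite spine.

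Let $(\tau_n,n\geq1)$ be $\T$-valued random variables. We have
\[
\dist(\tau_n)\underset{n\to+\infty}{\longrightarrow}\dist(\tau^*)
\]
if and only if, for all $\bt\in\T$, $2\leq j<H(\bt)$ and $E\in\cf$,
\begin{equation}\label{eq:cond}
\lim_{n\to+\infty}\Bigl(\P(\tau_n\in\bt\circledast_jE)-z^{|\bt|+2}\,\P(\tau_n\in E)\Bigr)=0,
\end{equation}
and $\lim_{n\to+\infty}\P(\tau_n=\bt)=0$ for all $\bt\in\T$.
\end{theo}

The proof rests on the following estimate, which is established in Sections \ref{sec:cuts} and \ref{sec:power}.

\begin{prop}\label{prop:key}
There exists $c_0>0$ with the following property. For every $h\geq0$, there are an integer $k\geq1$ and a finite set $\ca\subset\T$ such that $\ell(\bt)<k$ for all $\bt\in\ca$, and
\[
\sum_{\bt\in\ca}(H(\bt)-h-2)^+\,z^{|\bt|+2}\geq c_0(k+1).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{theo:main}]
We call \emph{conformal} a finite, non-negative, finitely additive measure $m$ on $\cf$ which vanishes on singletons and satisfies $m(\bt\circledast_jE)=z^{|\bt|+2}m(E)$ for all $\bt$, $j$ and $E\in\cf$.

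\esp\emph{Step 1: counting the grafts.} Fix $h$, take $k$ and $\ca$ from Proposition \ref{prop:key}, and let $\cp$ be the set of pairs $(\bt,j)$ with $\bt\in\ca$ and $h+2\leq j<H(\bt)$. Thus $\sum_{\cp}z^{|\bt|+2}\geq c_0(k+1)$.

Let $\bt'\in\T$ have more than $2\max_{\ca}(|\bt|+1)$ vertices, and suppose that $\bt'\in\bt\circledast_j\T$ for exactly $N\geq 1$ pairs of $\cp$. Each of these pairs gives a cut $pq$ of $\bt'$, and this cut determines the pair. The sides $\bt\cup\{p\}$ contain the root and fewer than half of the vertices, so they are nested. Consider the largest one. A self-avoiding path from the root to its vertex $p$ goes through the $N-1$ other cuts, and all its edges but the last one belong to $\bt$. Hence $N-2\leq\ell(\bt)<k$. So, outside a finite set, the sets $\bt\circledast_j\T$ overlap at most $k+1$ times. For every conformal $m$ and every $E\in\cf$, we obtain
\begin{equation}\label{eq:harnack}
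m(E)\geq\frac1{k+1}\sum_{(\bt,j)\in\cp}m\bigl(E\cap(\bt\circledast_j\T)\bigr)=\frac1{k+1}\sum_{(\bt,j)\in\cp}z^{|\bt|+2}\,m(E_{\bt,j}).
\end{equation}

\esp\emph{Step 2: two conformal measures overlap.} Let $m$ and $m'$ be conformal with the same total mass $M$. If $E$ is plain and $h$ is large enough, then each $E_{\bt,j}$ in \reff{eq:harnack} is $\emptyset$ or $\T$ by Lemma \ref{lem:graft}(iii). Therefore $m(E)+m'(E^c)\geq c_0M$. If $E\in\cf_h$ is arbitrary, the sets $E_{\bt,j}$ are plain, and a second use of \reff{eq:harnack} gives
\begin{equation}\label{eq:overlap}
m(E)+m'(E^c)\geq c_0^2M\quad\text{for all }E\in\cf.
\end{equation}

\esp\emph{Step 3: uniqueness.} Let $m$ and $m'$ be conformal with mass $1$. Their infimum
\[
m''(E)=\inf_{F\in\cf}\bigl(m(E\cap F)+m'(E\setminus F)\bigr)
\]
is finitely additive. It is conformal because, by Lemma \ref{lem:graft}(i) and (ii), the set $F_{\bt,j}$ runs over $\cf$ when $F$ does. So $m-m''$ and $m'-m''$ are conformal, with the same mass $1-m''(\T)$. By the definition of $m''(\T)$,
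\[
\inf_{F\in\cf}\bigl((m-m'')(F)+(m'-m'')(F^c)\bigr)=0.
\]
By \reff{eq:overlap}, their mass is $0$, and $m=m'$.

\esp\emph{Step 4: convergence.} Let $(\tau_n)$ satisfy the conditions of the theorem. Such a sequence exists: this is checked in the proof of Theorem \ref{theo:ex}, independently of the present proof. Every cluster point of the laws of $\tau_n$ in the compact space $[0,1]^{\cf}$ is conformal with mass $1$. By Step 3, $\P(\tau_n\in E)$ converges for every $E\in\cf$. So the laws of $r_h(\tau_n)$ form a weakly Cauchy sequence in $\ell^1(r_h(\T))$. By Schur's theorem \cite[Section IV.8]{ds}, they converge in norm. The limits are consistent probability measures. They define the law of a random variable $\tau^*$, which satisfies \reff{eq:graft} and a.s. does not belong to $\T$. This law is unique by Step 3. The necessity of the two conditions follows from \reff{eq:graft} and Lemma \ref{lem:graft}(ii).

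\esp\emph{Step 5: the spine.} Let $G_h$ be the set of infinite elements of $\bar\T$ in which some finite set of vertices contains rows $0,\ldots,h$ and is joined to its complement by exactly one edge. Let $G$ be the decreasing intersection of the sets $G_h$. Applying \reff{eq:harnack} to $E=\bigcup_{\cp}\bt\circledast_j\T$, we get $\P(\tau^*\in G_h)\geq c_0$. Thus $\P(\tau^*\in G)\geq c_0$.

Up to a translation, grafting only adds finitely many vertices and edges. So $\bt\circledast_j\bs\in G$ if and only if $\bs\in G$. Since \reff{eq:graft} extends to measurable sets, the measure $E\mapsto\P(\tau^*\in E\cap G)$ is conformal. By Step 3, it is equal to $\P(\tau^*\in G)\dist(\tau^*)$. Evaluating at $G$, we get $\P(\tau^*\in G)=1$.

A finite set with a single outgoing edge in $\tau^*$ has the same property in a finite animal, so it is connected. Hence $\tau^*$ is connected. The complement of such a set is then connected as well, and $\tau^*$ has one end.
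\end{proof}

\section{Examples}
\label{sec:ex}

We consider the conditioning on the total size and the conditioning on the number of leaves.

\begin{theo}\label{theo:ex}
Let $A(\bt)$ be the size of $\bt$ or its number of leaves. Let $\tau_n$ be chosen in $\{\bt\in\T;\ A(\bt)=n\}$ with probability proportional to $w$. Then
\[
\dist(\tau_n)\underset{n\to+\infty}{\longrightarrow}\dist(\tau^*).
\]
In particular, this holds for the uniform lattice tree and for the uniform polyomino with $n$ vertices.
\end{theo}

\begin{proof}
We first check that $u_n\geq\mathrm{e}^{-o(n)}$. For the size, this is \reff{eq:mass}. For the leaves, call an animal pointed if its lowest and highest rows each consist of a single leaf. Any animal becomes pointed after adding one vertex below its root and one above the leftmost vertex of its highest row. By \reff{eq:mass} and the pattern theorem, there is thus, for each large $k$, a family of pointed animals of size $k+2$ and of total weight $\mathrm{e}^{-o(k)}$, all having the same number $l+2$ of leaves, with $l\geq ck$. Stacking two pointed animals tip to tip destroys exactly two leaves. Stack $\lfloor(n-2)/l\rfloor$ members of the family, and then fewer than $l$ copies of a fixed pointed animal with three leaves, so as to get $n$ leaves. This gives $\liminf n^{-1}\log u_n\geq-o(k)/(ck)$, and we let $k$ go to infinity.

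Now fix $\bt$ and $j$. The difference $A(\bt\circledast_j\bs)-A(\bs)$ is bounded and depends only on the first rows of $\bs$. If it is equal to $d$ on $E\in\cf$, then Lemma \ref{lem:ratio} gives
\[
u_n(\bt\circledast_jE)=z^{|\bt|+2}u_{n-d}(E)=z^{|\bt|+2}u_n(E)+o(u_n).
\]
Summing over the values of $d$, we obtain \reff{eq:cond}. Since $\P(\tau_n=\bt)=0$ for $n$ large, Theorem \ref{theo:main} applies.
\end{proof}

\begin{rem}
Whole rows are prescribed in this convergence. For instance, the proportion of polyominoes with $n$ cells which have exactly $k$ cells in their lowest row converges for each $k$, and the limits add up to $1$.
\end{rem}

\section{Animals with few cuts}
\label{sec:cuts}

We set
\[
\Gamma(R)=\sum_{D(\bt)\leq R}D(\bt)\,w(\bt).
\]

\begin{theo}\label{theo:power}
There exists $\varepsilon>0$ such that $\Gamma(R)\geq R^\varepsilon$ for infinitely many integers $R$.
\end{theo}

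This theorem is proved in Section \ref{sec:power}. We deduce from it that, at suitable scales, a fixed proportion of $\Gamma(R)$ comes from animals with $\ell(\bt)=O(\Gamma(R))$.

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $M(R,k)$ be the total weight of the animals with $D(\bt)\leq R$ and $\ell(\bt)\geq k$. If a path of $\bt$ carries $3k$ cuts, each of the $k$ middle ones splits $\bt$ in two animals $\ba,\bb$ with $\ell(\ba)\geq k$ and $\ell(\bb)\geq k$. As the two sides are adjacent, $\gap(\ba,\bb)\in\{0,1\}$. Given $\ba$ and $\bb$ up to translation, this leaves at most $2(H(\ba)+H(\bb)+1)\leq3(D(\ba)+D(\bb))$ relative positions. Each position determines $\bt$ and the cut. Therefore
\begin{equation}\label{eq:quad}
k\,M(R,3k)\leq6\,\Gamma(R)\,M(R,k).
\end{equation}

Fix an integer $N$ with $N^\varepsilon\geq4$. By Theorem \ref{theo:power}, the sequence $\Gamma(N^i)/3^i$ is unbounded. So there are arbitrarily large $i$ such that $\alpha=\Gamma(N^i)/3^i\geq1$ and $\Gamma(N^l)\leq3^l\alpha$ for all $l\leq i$. For such an $i$, we set
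\[
k_l=3^l\lceil48N\alpha\rceil\quad\text{and}\quad f_l=\frac{N^l\,M(N^l,k_{l+1})}{3^l\alpha}\cdot
\]
For $1\leq l\leq i$, inequality \reff{eq:quad} gives
\[
M(N^l,k_{l+1})\leq\frac{M(N^l,k_l)}{8N}\leq\frac1{8N}\left(M(N^{l-1},k_l)+\frac{3^l\alpha}{N^{l-1}}\right).
\]
That is, $f_l\leq(1+f_{l-1}/3)/8$. As $f_0=0$, we get $f_i\leq1/4$.

Take $R=N^i$, $k=k_{i+1}$ and $\ca=\{\bt\in\T;\ D(\bt)\leq R,\ \ell(\bt)<k\}$. Then $k\leq3(48N+1)\Gamma(R)$ and $R\,M(R,k)\leq\Gamma(R)/4$. By symmetry between rows and columns, $\sum_{D(\bt)\leq R}H(\bt)w(\bt)\geq\Gamma(R)/2$. Hence
\[
\sum_{\bt\in\ca}(H(\bt)-h-2)^+w(\bt)\geq\frac{\Gamma(R)}4-(h+2)\sum_{D(\bt)\leq R}w(\bt).
\]
Since $\Gamma(R)\to+\infty$, the last sum is $o(\Gamma(R))$. So the right-hand side is at least $\Gamma(R)/8$ for $i$ large. This proves the proposition, with $c_0$ depending only on $N$ and $z$.
\end{proof}

\section{A power-law lower bound}
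\label{sec:power}

This section is devoted to the proof of Theorem \ref{theo:power}. An animal can be split in a past and a future which share one vertex, and the total weight of all intersecting pairs at scale $R$ is $O(\Gamma(2R)^2)$. By regrowing the past, we construct a random intersecting pair whose entropy, corrected by the weights, is of order $\log R$. We denote by $\Ent$ the Shannon entropy and by $I$ the mutual information, see \cite{ct}. The constants $C$ may change from line to line.

\subsection{Past and future}

We replace each polyomino by its minimal spanning tree for the lexicographic order on the midpoints of the edges. A sub-tree of such a tree is the minimal spanning tree of the polyomino formed by its vertices, since each other edge is still the largest one on the cycle it closes. In both cases, animals are thus encoded by a family of lattice trees which is stable under translation and under taking sub-trees.

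In this section, a tree $\bt$ is placed so that the lowest vertex of its leftmost column is the origin $o$. Ancestors and descendants refer to $o$, and a vertex is its own descendant. Let $\gamma$ be the path from $o$ to the lowest vertex of the rightmost column. For $1\leq c<W(\bt)$, let $u_c$ be the first vertex of $\gamma$ in column $c$, and let $y_c$ be its ordinate. Let $\bb_c$ be the sub-tree of descendants of $u_c$. Let $\ba_c$ be obtained from $\bt$ by removing the descendants of $u_c$ other than $u_c$. We call $S_c=(\ba_c,u_c)$ the \emph{past} at column $c$. We have $\ba_c\cap\bb_c=\{u_c\}$ and $|\ba_c|+|\bb_c|=|\bt|+1$. Moreover $S_c$ determines $S_{c'}$ for $c'\leq c$.

We start with a weaker bound. Set $\mu_n(x)=2^n\sum_{2^n\leq D(\bt)<2^{n+1}}x^{|\bt|}$.

\begin{lem}\label{lem:apriori}
We have $\limsup_{n\to+\infty}\mu_n(z)>0$.
\end{lem}

\begin{proof}
Let $R=2^n\geq4$. By symmetry, at least half of $\mu_n(x)$ comes from animals with $W(\bt)\geq R$. For these animals and $R/4\leq c<R/2$, the map $(\bt,c)\mapsto(\ba_c,\bb_c)$ is one-to-one, and both pieces satisfy $R/4\leq D<2R$. Two such animals have at most $16R^2$ relative positions in which they intersect. We deduce that, for $x\geq z$,
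\[
\mu_n(x)\leq C\bigl(\mu_n(x)+\mu_{n-1}(x)+\mu_{n-2}(x)\bigr)^2.
\]
Suppose that $\mu_n(z)\to0$, and fix $0<\beta<1/(9C)$. Choose $n_0\geq 2$ such that $\mu_n(z)<\beta$ for $n\geq n_0-2$. Then choose $x_1>z$ such that $\mu_{n_0-2}$ and $\mu_{n_0-1}$ are less than $\beta$ on $[z,x_1]$. By induction on $n\geq n_0$, the polynomial $\mu_n$ cannot take the value $\beta$ on $[z,x_1]$, so it stays below $\beta$ there. Thus $\sum_ka_kx_1^k<+\infty$, which contradicts $x_1>1/\lambda$.
\end{proof}

From now on, $R=2^n$ goes to infinity along a sequence on which $\mu_n(z)\geq c_1>0$. Let $Z$ be the total weight of the animals with $R\leq W(\bt)<2R$ and $H(\bt)<2R$, so that $Z\geq c_1/(2R)$. Let $T$ be one of these animals, chosen with probability $w(\bt)/Z$. The notations $S_c$, $u_c$, $y_c$ and $\bb_c$ now refer to $T$. Let $U$ be independent of $T$ and uniform on the integers of $\Lambda=[R/4,R/2)$. We set
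\[
X_0=(A_0,u)=S_U\quad\text{and}\quad B=\bb_U .
\]

\subsection{Growth and resampling}

A \emph{state} is a possible value $s=(\ba,x)$ of some $S_c$. Its column $c(s)$ is the abscissa of the marked leaf $x$. We set $M(s)=\P(S_{c(s)}=s)$, which defines a measure giving mass $1$ to each column. All the states below have their column in $[R/8,3R/4]$, and all the scales are $O(\sqrt R)$.

Let $r$ be a power of $2$. An \emph{$r$-block} is a set of columns of the form $[ir,(i+1)r)$. The \emph{anchor} $g_r(s)$ is the first vertex in column $r(\lfloor c(s)/r\rfloor-1)$ on the path from $o$ to $x$. It determines the $r$-block of $s$. Two states are \emph{$r$-equivalent} if they have the same tree and the same anchor $g_r$. They then have the same past at the column of this anchor. Let $\pi_r(s)$ be the ratio of $M(s)$ to the $M$-measure of its equivalence class. We use two random operations on a state $s$.
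\begin{itemize}
\item \emph{Resampling at scale $r$} replaces $s$ by an $r$-equivalent state $s'$, chosen with probability $\pi_r(s')$. It is reversible with respect to $M$, and preserves the tree and the $r$-block.
\item \emph{Growth by $L$} replaces $s$ by a sample of $S_{c(s)+L}$ conditionally on $S_{c(s)}=s$. It maps the law of $S_c$ to that of $S_{c+L}$. It only adds descendants to the marked leaf.
\end{itemize}

Set $\psi(s)=\log(z^{|\ba|}/M(s))$. Uniformly in $c$ and $r$, we have
\begin{equation}\label{eq:moments}
\E\bigl[-\log\pi_r(S_c)\bigr]\leq C\log R\quad\text{and}\quad\E\bigl[|\psi(S_c)|\bigr]\leq C\log R.
\end{equation}
Indeed, our trees have at most $4R^2$ vertices. So a class has at most $4R^2$ elements, and $\E[1/\pi_r(S_c)]\leq4R^2r$. By \reff{eq:mass}, $\E[\mathrm{e}^{\psi(S_c)}]\leq(4R^2)^2$. Summing over the possible futures gives $\mathrm{e}^{-\psi(s)}\leq(4R^2)^2/(zZ)$. Then \reff{eq:moments} follows from Jensen's inequality.

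We attach three quantities to a scale $r$. Since $\Lambda$ is a union of blocks,
\[
h_r=\E[-\log\pi_r(X_0)]=\Ent\bigl(u\bigm|A_0,g_r(X_0)\bigr).
\]
This quantity is non-decreasing in $r$, because $A_0$ and $g_r(X_0)$ determine $g_{2r}(X_0)$, and it is at most $\log(4R^2)$. Next, let $p_r$ be the probability that resampling $X_0$ at scale $4r$ changes its anchor $g_r$. Finally, fix a power of two $K\geq16$. For a state $s$, let $c'$ be the column of $g_{4r}(s)$ and let $s'$ be the past of $s$ at column $c'$. We define
\[
d_r(s)=\frac1{Kr}\sum_{c'+Kr<k\leq c'+2Kr}d_{\rm TV}\Bigl(\dist(y_k\,|\,S_{c(s)}=s),\ \dist(y_k\,|\,S_{c'}=s')\Bigr).
\]

\begin{lem}\label{lem:scales}
There is an absolute constant $C_1$ such that, for $n$ large (depending on $K$), at least $n/8$ powers of two $r\leq\sqrt R$ satisfy
\begin{equation}\label{eq:good}
h_{4r}-h_r\leq C_1,\qquad h_{4Kr}-h_{4r}\leq C_1\log K,\qquad\E[d_r(X_0)]\leq C_1/\sqrt K.
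\end{equation}
\end{lem}

\begin{proof}
Summed over $r$, the first two differences are at most $2\log(4R^2)$ and $\log_2(K)\log(4R^2)$. For $1\leq i<k<R$, set
\[
\phi(i,k)=\Ent(y_k\,|\,S_i)-\Ent(y_k\,|\,S_{i+1})\geq0.
\]
For each $k$, we have $\sum_i\phi(i,k)\leq\Ent(y_k)\leq\log(4R)$. By Pinsker's inequality, the expected square of the total variation distance which appears in $d_r(S_c)$ is at most $\frac12\sum_{c'\leq i<c}\phi(i,k)$. As $c-c'<8r$, a given $i$ appears for at most $8r$ values of $c$, and $Kr/2<k-i\leq2Kr$. Hence
\[
\E[d_r(X_0)^2]\leq\frac{16}{KR}\sum_{Kr/2<k-i\leq2Kr}\phi(i,k).
\]
A pair $(i,k)$ appears for at most two values of $r$. So $\sum_r\E[d_r(X_0)^2]\leq32\log(4R)/K$. There are at least $n/2$ values of $r$. By Markov's inequality, for $C_1$ large enough, each of the three conditions fails for at most a quarter of them.
\end{proof}

\subsection{Regrowing the past}

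We fix constants in the following order. First $\eta\in(0,1/100)$ is such that $\frac12\log(1/(4\eta))\geq C_1+5$, and $\kappa=\eta/32$. Then $K$ is such that $C_1/\sqrt K\leq\eta/32$. Finally $\delta\in(0,\eta)$ is such that $\frac\eta8\log(1/\delta)\geq C_1\log K+5$.

By Lemma \ref{lem:scales}, there are scales $r_1<\cdots<r_J\leq\sqrt R$ which satisfy \reff{eq:good} and $r_{j+1}\geq8Kr_j/\kappa$, with $J\geq c_2n$ for some constant $c_2>0$. We set
\[
(\rho_j,L_j,\sigma_j)=
\begin{cases}
(r_j,\ r_j,\ 4r_j)&\text{if }p_{r_j}\leq\eta\quad\text{(type I)},\\
(4r_j,\ 2Kr_j,\ 4Kr_j)&\text{if }p_{r_j}>\eta\quad\text{(type II)}.
\end{cases}
\]
Let $\Delta_j=\sigma_1+\cdots+\sigma_j$, with $\Delta_0=0$. Notice that
\[
2\rho_j+L_j\leq\sigma_j,\qquad\Delta_{j-1}\leq\kappa r_j,\qquad\Delta_J\leq8K\sqrt R.
\]

Let $\xi=(\xi_1,\ldots,\xi_J)$ be independent Bernoulli variables with parameter $\delta$, independent of $(T,U)$. We define states $X_j=(A_j,x_j)$ recursively, using independent randomness at each step.
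\begin{itemize}
\item If $\xi_j=0$, then $X_j=X_{j-1}$.
\item If $\xi_j=1$, we resample $X_{j-1}$ at scale $\rho_j$ to get $X'_j=(A_{j-1},x'_j)$. We then grow $X'_j$ by $L_j$ to get $X_j$.
\end{itemize}
The future $B$ is not used in this construction. The trees $A_j$ increase, so they all intersect $B$. We record two properties.

First, the anchor used at step $j$ lies less than $2\rho_j$ columns to the left of $x_{j-1}$ (with $x_0=u$). By induction,
\begin{equation}\label{eq:near}
|c(X_j)-U|\leq\Delta_j,\ \text{and $X_j$ and $X_0$ have the same past at column $U-\Delta_j$.}
\end{equation}

Second, both operations preserve $M$. Conditionally on $\xi$, the law of any $Y$ among the $X_j$ and $X'_j$ is therefore at most $4M/R$. It coincides with the law of $X_0$ except on the columns within distance $\Delta_J+1$ of the endpoints of $\Lambda$. Hence, uniformly in $j$ and $\xi$,
\begin{equation}\label{eq:stat}
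\E[f(Y)\,|\,\xi]=\E[f(X_0)]+o(1)\quad\text{whenever}\quad\max_c\E[|f(S_c)|]\leq C\log R.
\end{equation}
By \reff{eq:moments}, this applies to $\psi$ and to $\log\pi_r$, as well as to bounded functions. All the terms $o(1)$ below are uniform in $j$.

The next lemma shows that each modification can be detected. This is where planarity is used.

\begin{lem}\label{lem:detect}
For $n$ large and all $1\leq j\leq J$, we have
\[
I(\xi_j;A_j,B,u)\geq\delta\bigl(h_{\sigma_j}-h_{\rho_j}+5-\log2\bigr).
\]
\end{lem}

\begin{proof}
Let $\cd$ be an event determined by $(A_j,B,u)$ and possibly by independent randomness. Suppose that $\P(\cd\,|\,\xi_j=1)\geq\alpha$ and $\P(\cd\,|\,\xi_j=0)\leq\beta$, with $\delta+\beta<1$. The mutual information between $\xi_j$ and $\ind_\cd$ is at least $\delta$ times the relative entropy of $\dist(\ind_\cd\,|\,\xi_j=1)$ with respect to $\dist(\ind_\cd)$. As $\P(\cd)\leq\delta+\beta$, we get
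\[
I(\xi_j;A_j,B,u)\geq\delta\left(\alpha\log\frac1{\delta+\beta}-\log2\right).
\]
By \reff{eq:good} and the choice of the constants, it is enough to achieve $(\alpha,\beta)=(1/2,2\eta)$ for type I, and $(\alpha,\beta)=(\eta/8,0)$ for type II.

Write $r=r_j$. Let $v$ be the first vertex in column $U-\Delta_{j-1}$ on the path from $o$ to $u$. It is determined by $(A_j,u)$. By \reff{eq:near}, $u$, $x_{j-1}$ and all the vertices of $A_{j-1}\setminus A_0$ are descendants of $v$. Let $F$ be the event that $U-\Delta_{j-1}$ and $U+\Delta_{j-1}$ belong to the same $r$-block. It is independent of $\xi$, and $\P(F^c)\leq2\kappa$. On $F$, the vertices $v$, $u$ and $x_{j-1}$ lie in the same $r$-block, and $X_{j-1}$ and $X_0$ have the same anchors $g_r$ and $g_{4r}$.

\esp\emph{Type I.} Draw a state according to $\pi_{4r}$ among those with tree $A_j$ and anchor $g_{4r}(X_0)$, if there are any. This anchor is determined by $(A_j,u)$. Let $\cd$ be the event that the state drawn exists and is not in the $r$-block of $u$.

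If $\xi_j=0$ and $F$ holds, the draw is a resampling of $X_j$ at scale $4r$, and $X_j$ is in the $r$-block of $u$. By \reff{eq:stat}, such a resampling changes the $r$-block with probability at most $p_r+o(1)$. So $\P(\cd\,|\,\xi_j=0)\leq\eta+2\kappa+o(1)\leq2\eta$.

If $\xi_j=1$ and $F$ holds, then $X_j$ is in the $r$-block which follows that of $u$. With probability $3/4$, these two $r$-blocks are in the same $4r$-block. In that case $g_{4r}(X_j)=g_{4r}(X_0)$, and the draw is again a resampling of $X_j$. So $\P(\cd\,|\,\xi_j=1)\geq3/4-2\kappa-\eta-o(1)\geq1/2$.

\esp\emph{Type II.} Let $\cd$ be the event that $A_j\cap B$ contains a vertex which is not a descendant of $v$ in $A_j$. As $A_0\cap B=\{u\}$, this event cannot occur if $\xi_j=0$. We now work conditionally on $\xi_j=1$.

Let $F'$ be the event that $F$ holds, that $g_r(X'_j)\neq g_r(X_{j-1})$, and that the $r$-block of $X'_j$ is not to the right of that of $X_{j-1}$. By reversibility and \reff{eq:stat},
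\[
\P(F')\geq\eta/2-2\kappa-o(1).
\]
On $F'$, the vertex $x'_j$ is not a descendant of $v$. Indeed, if its block is strictly to the left, then the path from $o$ to $x'_j$ does not reach the column of $v$. If the blocks are equal, then this path avoids $g_r(X_{j-1})$, which is an ancestor of $v$. In particular, on $F'$, the path to $x'_j$ lies in $A_0\setminus\{u\}$. Since $x'_j$ is a leaf of $A_{j-1}$, neither of $u$ and $x'_j$ is an ancestor of the other. So the paths to these two vertices leave some vertex $f$ along two distinct edges.

Let $\cg$ be the $\sigma$-field generated by $\xi$ and by all the states up to and including $X'_j$. Given $\cg$, the tree $T$ and the state $X_j$ are independent. The law of $T$ is its conditional law given its past $X_0$, and $X_j$ is obtained by growing $X'_j$. Let $c'$ be the column of $g_{4r}(X_0)$. On $F'$, the states $X_0$ and $X'_j$ have the same past at column $c'$.

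Let $c'+Kr<k\leq c'+2Kr$. Then $\max(U,c(X'_j))<k\leq c(X_j)$ on $F'$. Consider the path of $T$ from $o$ to $u_k$, and the path of $A_j$ from $o$ to $x_j$ stopped at its first visit to column $k$. Let $y'_k$ be the ordinate of the endpoint of the second path. If these paths meet after $f$, they do so at a vertex of $B\cap(A_j\setminus A_{j-1})$. Such a vertex descends from $x'_j$ and not from $v$, so $\cd$ occurs.

Suppose that they do not meet after $f$. Both paths stay in columns $0,\ldots,k-1$ before their endpoints. Extend their common part by the horizontal half-line to the left of $o$, and extend their endpoints by horizontal half-lines to the right. We get three curves from $f$ to infinity which meet only at $f$. Their cyclic order at infinity is their cyclic order at $f$. So $y_k-y'_k$ is non-zero, and its sign is a $\cg$-measurable quantity.

Now, for two independent variables, the probability that a specified one is strictly larger than the other is at most $1/2$ plus the total variation distance between their laws. We compare the conditional laws of $y_k$ and of $y'_k$ with the law of $y_k$ given the common past at column $c'$, and we average over $k$. We obtain, on $F'$,
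\[
\P(\cd\,|\,\cg)\geq\frac12-d_r(X_0)-d_r(X'_j).
\]
By \reff{eq:good} and \reff{eq:stat}, we conclude that $\P(\cd)\geq\eta/4-\kappa-\eta/16-o(1)\geq\eta/8$.
\end{proof}

\subsection{The entropy balance}

\begin{proof}[Proof of Theorem \ref{theo:power}]
Let $\Omega$ be the whole history, which consists of $T$, $U$, $\xi$ and all the states $X'_j$ and $X_j$. We compute its entropy, and then bound what is lost when only $(A_J,B)$ is kept.

\esp\emph{Step 1: the entropy of $\Omega$.} We have $\Ent(T)+\E[|T|]\log z=\log Z$ and $\Ent(U)=\log(R/4)$. Conditionally on $\xi_j=1$, the resampling at step $j$ contributes
\[
\E[-\log\pi_{\rho_j}(X'_j)\,|\,\xi_j=1]=h_{\rho_j}+o(1).
\]
The growth has transition probability $M(X_j)/M(X'_j)$. Its contribution to the entropy, plus $\log z$ times the mean number of added vertices, is thus
\[
\E[\psi(X_j)-\psi(X'_j)\,|\,\xi_j=1]=o(1),
\]
by \reff{eq:stat}. Since $|A_0|+|B|=|T|+1$ and $ZR\geq c_1/2$, we get
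\begin{equation}\label{eq:ent1}
\Ent(\Omega)+\E\bigl[|A_J|+|B|\bigr]\log z\geq-C+\sum_{j=1}^J\Bigl(\Ent(\xi_j)+\delta h_{\rho_j}+o(1)\Bigr).
\end{equation}

\esp\emph{Step 2: recovering $u$.} Consider the sub-tree of $A_J$ spanned by $o$ and $A_J\cap B$. Walk in this sub-tree away from $o$. At each vertex, choose uniformly among its children and, if the vertex belongs to $B$, the option of stopping. There are at most $5$ options at each vertex. The strict ancestors of $u$ are not in $B$, and $A_0\cap B=\{u\}$. All the vertices added at one step have the same last common ancestor with $u$. So at most $\sum_j\xi_j$ strict ancestors of $u$ offer more than one option. The walk therefore stops at $u$ with probability at least $5^{-1-\sum_j\xi_j}$. Since it only uses $(A_J,B)$, we obtain
\begin{equation}\label{eq:ent2}
\Ent(u\,|\,A_J,B)\leq(1+\delta J)\log5.
\end{equation}

\esp\emph{Step 3: recovering the history.} Knowing $(A_J,B,u)$, we reveal successively for $j=J,\ldots,1$ the value of $\xi_j$ and, if $\xi_j=1$, the vertex $x_j$. In the latter case, $X'_j$ is the past of $X_j$ at column $c(X_j)-L_j$. So $A_{j-1}$ is known after stage $j$. At the end all of $\Omega$ is known, since $T=A_0\cup B$ and $U$ is the abscissa of $u$.

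Assume that $\xi_j=1$, and let $c'$ be the column of the anchor $g_{\rho_j}(X_{j-1})$. We have $c'\leq U+\Delta_{j-1}-\rho_j\leq U-\Delta_{j-1}$. By \reff{eq:near}, $X_j$ and $X_0$ have the same past at column $c'$. Moreover $c(X_j)<c'+2\rho_j+L_j\leq c'+\sigma_j$. So the anchor $g_{\sigma_j}(X_j)$ lies to the left of column $c'$, and it is the first vertex of its column on the path from $o$ to $u$. It is thus determined by $(A_j,u)$ and the $\sigma_j$-block of $X_j$. As $|c(X_j)-U|\leq\Delta_{j-1}+\rho_j+L_j\leq\sigma_j$, there are at most three possible blocks. Since $\pi_{\sigma_j}$ is a probability measure on each equivalence class, we get
\[
\Ent(x_j\,|\,A_j,u,\xi_j=1)\leq\log3+\E[-\log\pi_{\sigma_j}(X_j)\,|\,\xi_j=1]=\log3+h_{\sigma_j}+o(1).
\]
The chain rule gives
\begin{equation}\label{eq:ent3}
\Ent(\Omega\,|\,A_J,B,u)\leq\sum_{j=1}^J\Bigl(\Ent(\xi_j\,|\,A_j,B,u)+\delta(h_{\sigma_j}+\log3)+o(1)\Bigr).
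\end{equation}

\esp\emph{Step 4: conclusion.} We have $\Ent(A_J,B)=\Ent(\Omega)-\Ent(\Omega\,|\,A_J,B)$. We subtract \reff{eq:ent2} and \reff{eq:ent3} from \reff{eq:ent1} and use Lemma \ref{lem:detect}. For $n$ large, this gives
\begin{align*}
&\Ent(A_J,B)+\E\bigl[|A_J|+|B|\bigr]\log z\\
&\qquad\geq-C+\sum_{j=1}^J\Bigl(I(\xi_j;A_j,B,u)-\delta(h_{\sigma_j}-h_{\rho_j}+\log15)+o(1)\Bigr)\\
&\qquad\geq-C+J\bigl(\delta(5-\log30)+o(1)\bigr)\ \geq\ -C+\delta J.
\end{align*}
By Jensen's inequality, the left-hand side is at most the logarithm of the sum of $z^{|\ba|+|\bb|}$ over the possible values $(\ba,\bb)$ of $(A_J,B)$. Here $\ba$ is the tree of a state and $\bb$ is a future, so both are animals with $R/8\leq D<2R$. The position of $\ba$ is fixed, and $\bb$ intersects $\ba$. This sum is therefore at most
\[
16R^2\left(\frac{8\,\Gamma(2R)}R\right)^2=2^{10}\,\Gamma(2R)^2.
\]
We have obtained $2\log\Gamma(2R)\geq\delta c_2\log_2R-C$ along a sequence of values of $R$ going to infinity, which proves the theorem.
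\end{proof}

\end{document}
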